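\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\bD}{\mathbf D}
\newcommand{\fN}{\mathfrak N}
\DeclareMathOperator{\Rea}{Re}

\begin{document}
\title[Holomorphic calculus with optimal regularity]{Holomorphic calculus on $L^p(\ell^q)$ with optimal angle and optimal regularity}
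\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Generators $L$ of symmetric contraction semigroups are shown to have a holomorphic H\"ormander calculus on $L^p(X;\ell^q)$ at the optimal angle $\sigma$ for every boundary Sobolev order $s>1/2$. The order $1/2$ fails. The previous conditions were $s>3$, and $s>1$ for scalar functions. For $q\ne p'$ we also prove the sharp bound $\|L^{i\tau}\|\le Ce^{\sigma|\tau|}$, which removes the polynomial factor from the scalar estimate of Carbonaro and Dragi\v cevi\'c. For $q=p'$ a factor $|\tau|^{|1/2-1/p|}$ is necessary, and it is sufficient up to a logarithm.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $L$ be a nonnegative selfadjoint operator on $L^2(X,\mu)$, with $\mu$ $\sigma$-finite. Every bounded Borel function $m$ gives a bounded operator $m(L)$ on $L^2$, and a multiplier theorem says how much more must be asked of $m$ on other spaces. We call $L$ a \emph{generator} if $P_t=e^{-tL}$ contracts $L^r(X)$ for all $t>0$ and $1\le r\le\infty$. We look for estimates on $L^p(X;\ell^q)$ that hold for all generators with one constant.

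Let $\Sigma_\theta=\{z\ne0:|\arg z|<\theta\}$, and let $\eta\in C_c^\infty((0,\infty))$ equal one near $[1/2,2]$. For $m\in H^\infty(\Sigma_\theta)$, regularity on the boundary is measured by
\[
 \cH^s_\theta(m)=\|m\|_{H^\infty(\Sigma_\theta)}
 +\sum_{\pm}\sup_{t>0}\|\eta(\cdot)\,m(te^{\pm i\theta}\,\cdot)\|_{H^s(\R)}.
\]
The value $m(0)$ is given separately, and $\Pi_0$ is the projection onto $\ker L$. For $1<r,p,q<\infty$ put $r'=r/(r-1)$ and
\[
 \sigma_r=\arcsin|1-2/r|,\quad \sigma_{p,q}=\max\{\sigma_p,\sigma_q\},\quad
 \phi_r=\tfrac\pi2-\sigma_r,\quad \phi_{p,q}=\tfrac\pi2-\sigma_{p,q}.
\]

Universal multiplier theorems on $L^p$ go back to Stein \cite{Stein} and Cowling \cite{Cowling}. The Ornstein--Uhlenbeck operator shows that no angle below $\sigma_p$ is possible \cite{GCMST}. Carbonaro--Dragi\v cevi\'c \cite{CD} reached this angle. They proved
\begin{equation}\label{eq:CD}
 \|L^{i\tau}(I-\Pi_0)\|_{L^p\to L^p}\le C_p(1+|\tau|)^{1/2}e^{\sigma_p|\tau|},
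\end{equation}
and deduced a calculus of order $s>3/2$ from Meda's criterion \cite{Meda}. Haase--Pannasch \cite[Theorem~10.2]{HP} lowered the order to $s>1$. For the Ornstein--Uhlenbeck operator on $\R^n$, Mauceri--Meda--Sj\"ogren \cite{MMS} obtained \eqref{eq:CD} without the polynomial factor, using Mehler's formula and with a constant depending on $n$.

For vector-valued functions, Xu \cite{Xu} proved a calculus of some angle below $\pi/2$ for UMD lattices. Van Neerven \cite{vN} did so for Ornstein--Uhlenbeck operators and all UMD spaces. He \cite[Theorem~A]{He} recently showed that the optimal universal angle on $L^p(X;\ell^q)$ is $\sigma_{p,q}$, with the bound $(1+|\tau|)^2e^{\sigma_{p,q}|\tau|}$ for imaginary powers and the order $s>3$. That paper also records van Neerven's independent determination of the angle of analyticity in the Ornstein--Uhlenbeck case.

We determine the optimal order and the optimal power of $|\tau|$. Operator norms below are taken on $L^p(X;\ell^q)$.

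\begin{maintheorem}\label{thm:A}
Let $L$ be a generator, and let $1<p,q<\infty$ with $(p,q)\ne(2,2)$.
\begin{enumerate}
\item[(i)] If $s>1/2$ and $m\in H^\infty(\Sigma_{\sigma_{p,q}})$, then
\[
 \|m(L)\|\le C_{p,q,s}\bigl(\cH^s_{\sigma_{p,q}}(m)+|m(0)|\bigr).
\]
\item[(ii)] If $q\ne p'$, then for $\tau\in\R$
\[
 \|L^{i\tau}(I-\Pi_0)\|\le C_{p,q}\,e^{\sigma_{p,q}|\tau|}.
\]
\item[(iii)] If $q=p'$, then for $\tau\in\R$
\[
 \|L^{i\tau}(I-\Pi_0)\|\le C_p(1+|\tau|)^{|\frac12-\frac1p|}\log^2(2+|\tau|)\,e^{\sigma_{p,q}|\tau|}.
\]
\end{enumerate}
In the class of all generators, \textup{(i)} is false for $s=1/2$, \textup{(ii)} is attained up to a constant, and \textup{(iii)} is attained up to the logarithmic factor.
\end{maintheorem}

Parts (i) and (ii) are new already for scalar functions. In particular, the bound of \cite{MMS} holds with a constant independent of the dimension. The conjugate pairs are exceptional. For example, $L^4(\ell^q)$ has angle $\pi/6$ for all $4/3\le q\le4$, but a factor $|\tau|^{1/4}$ appears at $q=4/3$ and nowhere else. This factor does not raise the order in (i). We do not know whether the logarithm in (iii) can be removed.

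\medskip
\noindent\emph{Strategy of the proof.}
The semigroup is contractive on the rays $\arg z=\pm\phi_{p,q}$, and this gives the order $1/2$ for one dyadic piece of a multiplier. We show that treating all dyadic scales together costs only a logarithm of the time. This proves (i) without imaginary powers, and transference then gives (iii).

For (ii) we first estimate imaginary powers in a weaker norm, in which the dyadic scales are summed in $\ell^p$ or $\ell^q$. Here we move the critical exponent by about $|\tau|^{-1/2}$ in both directions. Since the angle moves with it, different frequencies receive different exponential weights, and real interpolation separates them. We then show that, modulo the weaker norm, imaginary powers grow at a strictly smaller exponential rate. Iteration combines the two facts without loss.

The lower bounds use Hamming cubes and the translation embedding of \cite{He}. Approximate eigenfunctions on the cubes reduce them to Fourier multipliers on the circle.

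\medskip
\noindent\emph{Organization of the paper.}
Section~\ref{sec:prep} contains the auxiliary estimates. The upper bounds are proved in Subsection~\ref{subsec:upper} and the lower bounds in Subsection~\ref{subsec:sharp}. Section~\ref{sec:app} treats sectorial maximal functions.

\section{Preparation}\label{sec:prep}

Fix $(p,q)\ne(2,2)$ and write
\[
 \sigma=\sigma_{p,q},\qquad\phi=\phi_{p,q},\qquad k=\cos\phi=\max\{|1-2/p|,|1-2/q|\}\in(0,1).
\]
Put $Y=L^p(X;\ell^q)$, and let $Z=Z_{p,q}$ be the space of sequences $F=(f_j)_{j\in\Z}$ in $Y$ with
\[
 \|F\|_Z=\Bigl\|\Bigl(\sum_j|f_j|^2\Bigr)^{1/2}\Bigr\|_Y<\infty.
\]
Moduli, squares and suprema are taken in each $\ell^q$ coordinate $\iota$ unless stated otherwise. Define $\bL F=(2^jLf_j)_j$ and $\bP_z=e^{-z\bL}$. In proving estimates we may assume that $\iota$ and $j$ run through finite sets. Implicit constants never depend on these sets, on $L$, or on $\tau$.

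\subsection{Reduction to matrices and classical estimates}

\begin{lemma}\label{lem:reduce}
Let $m$ be bounded and continuous on $(0,\infty)$. If $\|m(L)\|_{Y\to Y}\le A$ for all invertible generators on finite measure spaces with finitely many points, then $\|m(L)(I-\Pi_0)\|_{Y\to Y}\le2A$ for every generator.
\end{lemma}

\begin{proof}
The function $m_n(\lambda)=m(\lambda)(1-(1+n\lambda)^{-1})$ extends continuously to $[0,\infty)$. In the finite case $(1+nL)^{-1}$ contracts $Y$, by \eqref{eq:dom} below, so $\|m_n(L)\|\le2A$.

Let $L$ be arbitrary. For $h>0$ put $L_{h,E}=h+h^{-1}(I-EP_hE)$, where $E$ is the orthogonal projection onto the span of the indicators of finitely many disjoint sets of finite positive measure. On the range of $E$, this is an invertible generator on finitely many points. Let $E$ increase to $I$, then $h\to0$, then $n\to\infty$. By polynomial approximation in the first limit and the spectral theorem in the others, $m_n(L_{h,E})\to m(L)(I-\Pi_0)$ strongly on $L^2$. Fatou's lemma gives the bound for simple functions with finitely many coordinates, and these are dense.
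\end{proof}

The case $m=1$ shows that $\Pi_0$ is bounded. \emph{Until the end of Subsection~\ref{subsec:upper}, we therefore assume that $X$ is a finite set and $L$ is invertible.} Contractivity on $L^\infty$ makes the matrix $L$ diagonally dominant, so
\[
 Lf(x)=v(x)f(x)+\frac1{\mu(x)}\sum_{y\ne x}w_{xy}\bigl(f(x)-\varsigma_{xy}f(y)\bigr),
\]
with $v\ge0$, $w_{xy}=w_{yx}\ge0$, $|\varsigma_{xy}|=1$ and $\varsigma_{yx}=\overline{\varsigma_{xy}}$. Let $L^\sharp$ be the same operator with $\varsigma\equiv1$. The semigroup $S_t=e^{-tL^\sharp}$ is symmetric and sub-Markovian, and
\begin{equation}\label{eq:dom}
 |P_tf|\le S_t|f|,\qquad \Bigl\|\sup_{t\ge0}S_t|f|\Bigr\|_b\le C_b\|f\|_b\quad(1<b\le\infty).
\end{equation}
The second inequality is Stein's maximal theorem \cite[Chapter~III]{Stein}.

By \cite[Theorem~4]{Xu}, $L$ has a bounded $H^\infty$ calculus on $Y$ of some angle below $\pi/2$. The angle and the bound can be chosen independently of $L$, since direct sums of generators are generators. Fix a larger angle $\vartheta<\pi/2$. The lattice $Y$ has property $(\alpha)$, so \cite[Theorem~5.3]{KW} gives
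\begin{equation}\label{eq:KW}
 \|(m_j(L)f_j)_j\|_Z\lesssim\sup_j\|m_j\|_{H^\infty(\Sigma_\vartheta)}\,\|(f_j)_j\|_Z.
\end{equation}
Put $\psi(\lambda)=\lambda e^{-\lambda}$ and $\cS_af=(\psi^a(2^jL)f)_j$. For each integer $a\ge1$,
\begin{equation}\label{eq:LP}
 \|\cS_af\|_Z\simeq\|f\|_Y.
\end{equation}
The upper bound follows from the calculus and Khintchine's inequality. It holds for any symbol with power decay at $0$ and $\infty$ in $\Sigma_\vartheta$. For the lower bound take $\Psi(\lambda)=c\int_1^2\psi(u\lambda)^{a+1}du/u$, normalized by $\sum_j\Psi(2^j\lambda)=1$, and use the upper bound for $\Psi/\psi^a$ on $Y^*$.

We shall also use a simple averaging device. If $h\in L^1(I)$ for a closed interval $I$, and $t(y)$ is the quantile function of $|h|/\|h\|_1$, then
\begin{equation}\label{eq:avg}
 \int_Ih(t)T_t\,dt=\|h\|_1\int_0^1\epsilon(y)T_{t(y)}\,dy,\qquad|\epsilon(y)|\le1,\quad t(y)\in I.
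\end{equation}
Thus a bound for diagonal operators with arbitrary times in $I$ passes to diagonal operators with arbitrary kernels in the unit ball of $L^1(I)$.

\subsection{A two-weight inequality}

The next proof combines heat-flow monotonicity with a two-point inequality, in the manner of \cite{CD,HaaseForms}. Weights transported by the semigroup are used for a different purpose in \cite{DKP}.

\begin{lemma}\label{lem:weight}
Let $z=te^{i\theta}$ with $t\ge0$ and $|\theta|\le\phi$. For strictly positive functions $\alpha,\beta$ and Hilbert-valued $f$,
\[
 \int_X|P_zf|^2\Bigl(\frac{\beta}{S_t\alpha}\Bigr)^kd\mu
 \le\int_X|f|^2\Bigl(\frac{S_t\beta}{\alpha}\Bigr)^kd\mu.
\]
\end{lemma}

\begin{proof}
We may take $f$ scalar. For $0\le s\le t$ put $u=P_{se^{i\theta}}f$, $\alpha_s=S_s\alpha$, $\beta_s=S_{t-s}\beta$ and $\omega=(\beta_s/\alpha_s)^k$. Then
\[
 -\frac d{ds}\int|u|^2\omega
 =2\Rea\Bigl(e^{i\theta}\int Lu\;\bar u\,\omega\Bigr)
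 -k\int|u|^2\omega\Bigl(\frac{L^\sharp\alpha_s}{\alpha_s}+\frac{L^\sharp\beta_s}{\beta_s}\Bigr).
\]
We show that this is nonnegative. Put $c=\cos\theta\ge k$. The potential contributes $2(c-k)\int v|u|^2\omega\ge0$. For a pair $\{x,y\}$ write
\[
 g=u\omega^{1/2},\quad a=\alpha_s(y)/\alpha_s(x),\quad b=\beta_s(y)/\beta_s(x),\quad e^{2d}=b/a.
\]
The pair contributes $w_{xy}$ times
\[
 A_1|g(x)|^2+A_2|g(y)|^2-2\Rea\bigl(A_3\,\varsigma_{xy}\,g(y)\overline{g(x)}\bigr),
\]
where
\begin{gather*}
 A_1=2(c-k)+k(a+b),\qquad A_2=2(c-k)+k(a^{-1}+b^{-1}),\\
 A_3=e^{i\theta-kd}+e^{-i\theta+kd}.
\end{gather*}
We have $(a+b)(a^{-1}+b^{-1})=4\cosh^2d$. By Cauchy--Schwarz, then $c\ge k$, then $k\le1$,
\[
 \tfrac14A_1A_2\ge\bigl(c+k(\cosh d-1)\bigr)^2\ge c^2+k^2\sinh^2d\ge c^2+\sinh^2(kd)=\tfrac14|A_3|^2.
\]
Hence each contribution is nonnegative.
\end{proof}

Part (a) below is \cite[Proposition~2.7]{He}. We obtain it together with part (b), in which the time may depend on the fibre coordinate.

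\begin{proposition}\label{prop:contract}
\textup{(a)} If $z\in\overline{\Sigma_\phi}$ and $H$ is a Hilbert space, then $P_z$ contracts $L^p(X;\ell^q(H))$.

\textup{(b)} Let $q'<p<q$, let $\Omega$ be a $\sigma$-finite measure space, and let $z:\Omega\to\overline{\Sigma_\phi}$ be measurable. Then $(F_\omega)\mapsto(P_{z(\omega)}F_\omega)$ is bounded on $L^p(X;L^q(\Omega))$. The bound depends only on $(p,q)$ and is locally uniform in this range.
\end{proposition}

\begin{proof}
Suppose $|f|\le\alpha^k\gamma^{1-k}$ and $|g|\le\beta^k\tilde\gamma^{1-k}$, with $\alpha,\beta>0$, and put $t=|z|$. Cauchy--Schwarz, Lemma~\ref{lem:weight} and H\"older's inequality give
\begin{equation}\label{eq:interp}
\begin{aligned}
 |\langle P_zf,g\rangle|
 &\le\Bigl(\int(\alpha S_t\beta)^k\gamma^{2-2k}\Bigr)^{1/2}\Bigl(\int(\beta S_t\alpha)^k\tilde\gamma^{2-2k}\Bigr)^{1/2}\\
 &\le\langle S_t\alpha,\beta\rangle^k\bigl(\|\gamma\|_2\|\tilde\gamma\|_2\bigr)^{1-k}.
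\end{aligned}
\end{equation}
By continuity this holds for $\alpha,\beta\ge0$. The definition of $k$ provides $b,c\in[1,\infty]$ with
\begin{equation}\label{eq:bc}
 \frac1p=\frac kb+\frac{1-k}2,\qquad\frac1q=\frac kc+\frac{1-k}2.
\end{equation}
Let $F$ have norm one in $L^p(X;L^q(\Omega;H))$, and put $N(x)=\|F(x)\|_{L^q(\Omega;H)}$. Then $|F_\omega|=\alpha_\omega^k\gamma_\omega^{1-k}$, where
\[
 \alpha_\omega=N^{p/b}(|F_\omega|/N)^{q/c},\qquad\gamma_\omega=N^{p/2}(|F_\omega|/N)^{q/2},
\]
both taken to be zero where $F_\omega=0$. These lie in the unit balls of $L^b(L^c)$ and $L^2(L^2)$. Factor a unit vector $G$ of the dual space in the same way, with $\beta$ in the unit ball of $L^{b'}(L^{c'})$. By \eqref{eq:interp} and H\"older's inequality,
\[
 \int_\Omega|\langle P_{z(\omega)}F_\omega,G_\omega\rangle|\,d\omega
 \le\Bigl(\int_\Omega\langle S_{|z(\omega)|}\alpha_\omega,\beta_\omega\rangle\,d\omega\Bigr)^k.
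\]
If $z$ is constant the right side is at most one, since the positive operator $S_t$ contracts $L^b(L^c)$. In (b) we have $c=\infty$ and $1<b<\infty$. Thus $\alpha_\omega\le N^{p/b}$, and \eqref{eq:dom} bounds the right side by $C_b^k$.
\end{proof}

\subsection{Square functions on the boundary rays}

In the following proof the scales are added one at a time, as in proofs of Burkholder--Rosenthal inequalities \cite{Burkholder}. Area integrals over growing discs take the place of the increasing square function of a martingale.

\begin{proposition}\label{prop:log}
If $z_j\in\overline{\Sigma_\phi}$ and $|z_j|\le T$ for all $j$, then
\[
 \|(P_{2^j(1+z_j)}f_j)_j\|_Z\lesssim\log(2+T)\,\|(f_j)_j\|_Z.
\]
\end{proposition}

\begin{proof}
By duality assume $q\le p$. Fix $0<\varepsilon<1/20$ such that the closed discs of radius $7\varepsilon$ about $1/2$ and $1$ lie in $\Sigma_{\pi/2-\vartheta}$. For $w$ in these discs and arbitrary $s_l>0$, \eqref{eq:KW} gives
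\begin{equation}\label{eq:inner}
 \|(P_{s_lw}f_l)_l\|_Z\lesssim\|(f_l)_l\|_Z.
\end{equation}
Call a finite sequence of pairs $(s_l,\zeta_l)\in(0,\infty)\times\overline{\Sigma_\phi}$ \emph{separated} if
\[
 s_{l+1}+|\zeta_{l+1}|\le\varepsilon s_l\quad\text{for all }l.
\]
The pairs $(2^j,2^jz_j)$, in decreasing order of $j$, split into $O(\log(2+T))$ separated sequences. Let $R$ be the supremum of the norms of $(f_l)\mapsto(P_{s_l+\zeta_l}f_l)$ on $Z$, over all separated sequences of length at most $N$. By Proposition~\ref{prop:contract}(a), $R\le N$. It suffices to prove $R\lesssim1$ uniformly in $N$. Fix a separated sequence, extended if necessary to length $N$, and let $\|(f_l)\|_Z=1$.

\medskip
\noindent\emph{Step 1. The partial evolutions.}
Put $\eta_n=\sum_{l>n}\zeta_l$, and note that $\sum_{l>n}|\zeta_l|\le2\varepsilon s_n$. Define
\[
 h_n=P_{s_n-\eta_n}f_n,\qquad U_n=(P_{s_l+\zeta_l-\eta_n}f_l)_{l\le n}.
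\]
Then $U_n=P_{\zeta_n}(U_{n-1},h_n)$, and $U_N$ is the sequence to be estimated. Cauchy's formula gives
\[
 \sup_n|U_n|\lesssim\int_{|w-1/2|=7\varepsilon}\Bigl(\sum_l|P_{s_l/2+\zeta_l}P_{s_lw}f_l|^2\Bigr)^{1/2}|dw|.
\]
The pairs $(s_l/2,\zeta_l)$ with $l$ even form a separated sequence, and so do those with $l$ odd. Hence, by \eqref{eq:inner},
\begin{equation}\label{eq:Umax}
 \bigl\|\sup_n|U_n|\bigr\|_Y\lesssim R.
\end{equation}

\medskip
\noindent\emph{Step 2. Growing discs.}
For $l\le n$, let $D_{l,n}$ be the disc with centre $s_l$ and radius $4\varepsilon s_l+\sum_{l<l'\le n}|\zeta_{l'}|\le6\varepsilon s_l$. Consider
\[
 A_n=(s_l^{-1}P_wf_l)_{l\le n,\;w\in D_{l,n}},
\]
whose coordinates take values in $\bigoplus_{l\le n}L^2(D_{l,n})$, with area measure. Put $a_n=|A_n|$, and $a_n=0$ for $n\le0$. Then
\begin{equation}\label{eq:an}
 a_{n-1}\le a_n,\quad|h_n|^2\lesssim a_n^2-a_{n-1}^2,\quad|P_{\zeta_n}A_n|\ge a_{n-1},\quad\|a_N\|_Y\lesssim1.
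\end{equation}
The first property is clear. The second is the mean value inequality on the disc of radius $2\varepsilon s_n$ about $s_n-\eta_n$, which lies in $D_{n,n}$. The third holds because $D_{l,n}+\zeta_n\supset D_{l,n-1}$ for $l<n$. The fourth follows from \eqref{eq:inner} and Cauchy's formula on $|w-1|=7\varepsilon$.

\medskip
\noindent\emph{Step 3. Telescoping.}
Define nonnegative $u_n,v_n$ by $v_0=0$ and
\[
 u_n^2=|U_{n-1}|^2+|h_n|^2+a_n^2,\qquad v_n^2=|U_n|^2+a_{n-1}^2.
\]
Apply $P_{\zeta_n}$ to $(U_{n-1},h_n,A_n)$. Proposition~\ref{prop:contract}(a) and \eqref{eq:an} give $\|v_n\|_Y\le\|u_n\|_Y$. Moreover,
\[
 0\le u_n^2-v_{n-1}^2\lesssim a_n^2-a_{n-2}^2.
\]
We use $x^\gamma-y^\gamma\le\max\{1,\gamma\}x^{\gamma-1}(x-y)$ for $x\ge y\ge0$, first with $\gamma=p/q$ and then with $\gamma=q/2$. With $u^*=\sup_nu_n$, and since $p\ge q$,
\begin{align*}
 \|U_N\|_Z^p&\le\sum_n\bigl(\|u_n\|_Y^p-\|v_{n-1}\|_Y^p\bigr)\\
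 &\lesssim\int_X\|u^*\|_{\ell^q}^{p-q}\sum_\iota\sum_nu_{n,\iota}^{q-2}\,(a_{n,\iota}^2-a_{n-2,\iota}^2)\,d\mu,
\end{align*}
where terms with $a_{n,\iota}=0$ are omitted. If $q\le2$, then $u_n\ge a_n$ and concavity bound each summand by $\frac2q(a_{n,\iota}^q-a_{n-2,\iota}^q)$. The double sum is then $O(\|a_N\|_{\ell^q}^q)$. If $q>2$, it is at most $2\|u^*\|_{\ell^q}^{q-2}\|a_N\|_{\ell^q}^2$. Put $\kappa=\min\{q,2\}$. By H\"older's inequality, \eqref{eq:Umax} and \eqref{eq:an},
\[
 \|U_N\|_Z^p\lesssim\|u^*\|_Y^{p-\kappa}\|a_N\|_Y^\kappa\lesssim(1+R)^{p-\kappa}.
\]
Thus $R^p\lesssim(1+R)^{p-\kappa}$. Since $R$ is finite, $R\lesssim1$.
\end{proof}

\subsection{An oscillatory integral in a weaker norm}\label{subsec:single}

For $\tau\ge1$ and a smooth function $\chi$ supported in $[4,16]$, put
\begin{equation}\label{eq:W}
 h(t)=\tau^{-1/2}t^{i\tau}\chi(t/\tau),\qquad W_\chi(\lambda)=\int_0^\infty h(t)e^{-te^{i\phi}\lambda}\,dt.
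\end{equation}
Contractivity alone bounds $W_\chi(L)$ by $\|h\|_1\lesssim\tau^{1/2}$. We remove this factor in two cases, according as the outer or the fibre exponent determines the angle:
\[
\begin{array}{llll}
 \text{(O)}&p'<q\le2<p,&r=p,&B_u(\Omega)=L^u(X\times\Omega;\ell^q);\\[3pt]
 \text{(F)}&q'<p<q,&r=q,&B_u(\Omega)=L^p(X;L^u(\Omega\times\N)).
\end{array}
\]
In both cases $r>2$ and $\phi=\phi_r$. Put $B=B_r(\Z)$, where $\Z$ carries the scale index $j$. By Minkowski's inequality and $\ell^2\subset\ell^r$, we have $\|F\|_B\le\|F\|_Z$. Proposition~\ref{prop:contract} gives, uniformly for $u$ near $r$,
\begin{equation}\label{eq:D}
 \|(P_{z(\omega)}F_\omega)\|_{B_u(\Omega)}\lesssim\|F\|_{B_u(\Omega)}\qquad\text{if }z(\omega)\in\overline{\Sigma_{\phi_u}}\text{ for all }\omega.
\end{equation}

\begin{proposition}\label{prop:single}
In cases \textup{(O)} and \textup{(F)} there is $\tau_0=\tau_0(p,q)$ such that
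\[
 \|W_\chi(\bL)\|_{B\to B}\lesssim\|\chi\|_{C^2},\qquad\tau\ge\tau_0.
\]
\end{proposition}

\begin{proof}
Let $\|\chi\|_{C^2}\le1$ and $\bT_t=\bP_{te^{i\phi}}$. In this proof $|F|$ denotes the $\ell^q$ norm in case (O), and the coordinatewise modulus in case (F). Accordingly, a \emph{point} is a pair $(x,j)$ in case (O) and a triple $(x,j,\iota)$ in case (F). The norm of $B_u(\Z)$ is also applied to scalar functions of the point.

\medskip
\noindent\emph{Step 1. Decomposition in frequency.}
Let $g(t)=t^{\tau-1}e^{-t}/\Gamma(\tau)$ for $t>0$, and $g(t)=0$ otherwise. For fixed $C$ and large $\tau$, this gamma density satisfies
\begin{equation}\label{eq:gamma}
 \|g\|_\infty\lesssim\tau^{-1/2},\quad\|g^{(d)}\|_1\lesssim\tau^{-d/2}\ \ (d\le2),\quad\int g(t)e^{C|t-\tau|/\sqrt\tau}dt\lesssim1.
\end{equation}
These follow from Stirling's formula, from $\int g\,((\log g)')^2=\int g\,|(\log g)''|=(\tau-2)^{-1}$, and from $\int g(t)e^{yt}dt=(1-y)^{-\tau}$. For $a\in\R$ put $g_a(t)=e^{iat}g(t)$ and
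\[
 G_a=\int_0^\infty g_a(t)\bT_t\,dt,\qquad M_a=G_a\int_0^\infty h(t+3\tau)\bT_t\,dt.
\]
Fourier inversion gives $\int_\R e^{-3ia\tau}G_a^3\,da=2\pi(g*g*g)(3\tau)\,\bT_{3\tau}$. Here $g*g*g$ is the gamma density of parameter $3\tau$, whose value at $3\tau$ is comparable to $\tau^{-1/2}$. With $d\nu=\sqrt\tau\,da$ we obtain
\begin{equation}\label{eq:gabor}
 W_\chi(\bL)=c_\tau\int_\R e^{-3ia\tau}G_aM_aG_a\,d\nu(a),\qquad c_\tau\simeq1.
\end{equation}

The kernel of $M_a$ is a translate of $g_a*h$. A smooth partition of unity splits $h$ into $O(\sqrt\tau)$ pieces $h_n$, supported in $|t-n\sqrt\tau|\le\sqrt\tau$. The numbers $a_n=\sqrt\tau/n$ lie in $(0,1/2)$ and are spaced at distances comparable to $\tau^{-1/2}$. Since $|\tau/t-a_n|\lesssim\tau^{-1/2}$ on the support of $h_n$,
\[
 \|(\partial_t-ia_n)^dh_n\|_1+\|(\partial_t-ia)^dg_a\|_1\lesssim\tau^{-d/2},\qquad d=0,1,2.
\]
Apply the square of $i(a-a_n)=(\partial_t-ia_n)-(\partial_t-ia)$ to $g_a*h_n$. This yields
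\[
 \|g_a*h\|_1\lesssim\sum_n(1+\tau|a-a_n|^2)^{-1}.
\]
The sum is $O(1)$ for all $a$, and $O(\tau^{-1/2}a^{-2})$ for $|a|\ge1$. By \eqref{eq:D}, the part $|a|\ge1$ of \eqref{eq:gabor} therefore has norm $O(1)$ on $B$.

\medskip
\noindent\emph{Step 2. Analysis.}
The Hausdorff--Young inequality $L^{r'}\to L^r$ holds for scalar functions, and for $\ell^q$-valued functions when $r'\le q\le r$. Apply it at each point, and then use Minkowski's inequality, noting that $r'\le\min\{p,r\}$. By \eqref{eq:D} and \eqref{eq:gamma},
\[
 \Bigl\|\Bigl(\int|G_aF|^rd\nu\Bigr)^{1/r}\Bigr\|_B
 \lesssim\tau^{\frac1{2r}}\Bigl(\int g(t)^{r'}\|\bT_tF\|_B^{r'}dt\Bigr)^{1/r'}\lesssim\|F\|_B.
\]
By \eqref{eq:avg} and \eqref{eq:D}, the family $(M_a)$ acts boundedly on $B_r(\R\times\Z)$. Hence
\begin{equation}\label{eq:Lambda}
 H_a=e^{-3ia\tau}M_aG_aF,\qquad\Lambda=\Bigl(\int_{|a|\le1}|H_a|^rd\nu\Bigr)^{1/r}
\end{equation}
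satisfy $\|\Lambda\|_B\lesssim\|F\|_B$. It remains to prove $\|U\|_B\lesssim\|\Lambda\|_B$ for $U=\int_{|a|\le1}G_aH_a\,d\nu$.

\medskip
\noindent\emph{Step 3. Moving the exponent.}
Define $1/u_\pm=1/r\pm\tau^{-1/2}$. Since $\phi_u=\arccos(1-2/u)$ for $u>2$,
\[
 \delta_\pm:=\phi_{u_\pm}-\phi=\pm c_0\tau^{-1/2}+O(\tau^{-1}),\qquad c_0=2/\sin\phi.
\]
For $|a|\le1$ and large $\tau$, we may rotate the ray of integration:
\[
 G_a=e^{i\delta_\pm}\int_0^\infty g_a(te^{i\delta_\pm})\,\bP_{t\exp(i\phi_{u_\pm})}\,dt.
\]
On the new rays,
\[
 |g_a(te^{i\delta_\pm})|=g(t)\,e^{t(1-\cos\delta_\pm)-at\sin\delta_\pm}
 \lesssim e^{\mp c_0\sqrt\tau\,a}\,g(t)e^{C|t-\tau|/\sqrt\tau}.
\]
Let $(H^n_a)$ be any family with an additional index $n\in\Z$. Integrate first in $a$, then apply \eqref{eq:D} for fixed $t$, and finally use \eqref{eq:gamma}. We obtain
\begin{equation}\label{eq:pm}
 \Bigl\|\int_{|a|\le1}G_aH^n_a\,d\nu\Bigr\|_{B_{u_\pm}(\Z^2)}
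 \lesssim\Bigl\|\int_{|a|\le1}e^{\mp c_0\sqrt\tau\,a}|H^n_a|\,d\nu\Bigr\|_{B_{u_\pm}(\Z^2)},
\end{equation}
where $\Z^2$ carries $(j,n)$.

\medskip
\noindent\emph{Step 4. Synthesis.}
We interpolate between the two estimates \eqref{eq:pm}, following the method of means of Lions--Peetre \cite{LP}. Put $\Theta=\|\Lambda\|_B$ in case (O), and $\Theta(x)=\|\Lambda(x,\cdot)\|_{\ell^r(\Z\times\N)}$ in case (F). In both cases
\begin{equation}\label{eq:Theta}
 \|\Theta\,(\Lambda/\Theta)^{r/u}\|_{B_u(\Z)}=\|\Lambda\|_B.
\end{equation}
At points where $\Lambda>0$, let $H^n_a=H_a$ if
\[
 n\le c_0\sqrt\tau\,a+r\tau^{-1/2}\log(\Lambda/\Theta)<n+1,
\]
and let $H^n_a=0$ in all other cases. Define $\Lambda_n$ from $H^n$ as in \eqref{eq:Lambda}, so that $\sum_n\Lambda_n^r=\Lambda^r$. At each point only $O(\sqrt\tau)$ of the $\Lambda_n$ are nonzero. Since $|1/u_\pm-1/r|=\tau^{-1/2}$, it follows that $\|(\Lambda_n)\|_{\ell^{u_\pm}}\lesssim\Lambda$. Also, at each point $H^n_a$ vanishes outside a set of $a$ of $\nu$-measure $1/c_0$. H\"older's inequality gives
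\[
 e^{\pm n}\int_{|a|\le1}e^{\mp c_0\sqrt\tau\,a}|H_a^n|\,d\nu\lesssim(\Lambda/\Theta)^{\pm r/\sqrt\tau}\Lambda_n.
\]
The $\ell^{u_\pm}$ norm in $n$ of the right side is $O(\Theta(\Lambda/\Theta)^{r/u_\pm})$. Put
\[
 U^n=\int_{|a|\le1}G_aH^n_a\,d\nu,\qquad E_\pm=\sup_ne^{\pm n}|U^n|.
\]
Apply \eqref{eq:pm} to $(e^{\pm n}H^n_a)$. By \eqref{eq:Theta}, $\|E_\pm\|_{B_{u_\pm}(\Z)}\lesssim\|\Lambda\|_B$. Finally,
\[
 |U|\le\sum_n\min\{e^{-n}E_+,e^nE_-\}\lesssim(E_+E_-)^{1/2}.
\]
Since $1/u_++1/u_-=2/r$, H\"older's inequality gives $\|U\|_B\lesssim\|\Lambda\|_B$.
\end{proof}

\subsection{A commutator estimate}

Put $\bD_\tau=\bL^{-i\tau}\psi^2(\bL)$. For Hilbert fibres, all growth of $\bD_\tau$ can be placed on the weaker norm.

\begin{lemma}\label{lem:comm}
Let $2<r<\infty$ and $\tau\in\R$. There are constants $C=C(r)$ and $C_\tau=C(r,\tau)$ such that
\[
 \|\bD_\tau F\|_{Z_{r,2}}\le C\|F\|_{Z_{r,2}}+C_\tau\Bigl(\sum_j\|f_j\|_{L^r(X;\ell^2)}^r\Bigr)^{1/r}.
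\]
\end{lemma}

\begin{proof}
Here $|\cdot|$ is the $\ell^2$ norm, and $\vartheta$ refers to the pair $(r,2)$. The map $\lambda\mapsto(1+\lambda)^{-1}$ sends $\overline{\Sigma_\vartheta}\cup\{\infty\}$ onto a closed lens. By Mergelyan's theorem there is a polynomial $Q$, depending on $\tau$, with
\[
 \bigl|(1+2\lambda)\lambda^{-i\tau}\psi(\lambda)^2-Q((1+\lambda)^{-1})\bigr|\le1,\qquad\lambda\in\Sigma_\vartheta.
\]
In particular $\sup_{[0,1]}|Q|\lesssim1$, independently of $\tau$. Put $R_j=(1+2^jL)^{-1}$. By \eqref{eq:KW} it suffices to estimate $(R_{j+1}Q(R_j)f_j)_j$.

Let $\rho=(r/2)'$, and let $\omega\ge0$ with $\|\omega\|_\rho=1$. Put
\[
 R_j^\sharp=(1+2^jL^\sharp)^{-1},\qquad\omega_j=R_j^\sharp\omega,\qquad a_j=\omega_{j+1}^{1/2}.
\]
We have $|R_{j+1}f|^2\le R^\sharp_{j+1}|f|^2$, and $\|Q(R_j)\|_{2\to2}\lesssim1$. Therefore
\begin{equation}\label{eq:split}
\begin{aligned}
 \sum_j\int|R_{j+1}Q(R_j)f_j|^2\omega&\le\sum_j\|a_jQ(R_j)f_j\|_2^2\\
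 &\lesssim\sum_j\|a_jf_j\|_2^2+\sum_j\|[a_j,Q(R_j)]f_j\|_2^2.
\end{aligned}
\end{equation}
The first sum is $O(\|F\|_{Z_{r,2}}^2)$, because $\|\sup_j\omega_j\|_\rho\lesssim1$ by \eqref{eq:dom}.

Let $R^\sharp_j(x,y)$ be the matrix entries of $R_j^\sharp$, and define
\[
 o_j^{2\rho}=\sum_{x,y}\mu(x)R_j^\sharp(x,y)\,|a_j(x)-a_j(y)|^{2\rho}.
\]
Since $1/2=1/(2\rho)+1/r$, the inequalities of Jensen and H\"older give $\|[a_j,R_j]f\|_2\le o_j\|f\|_r$. Expand $[a_j,R_j^n]=\sum_{l<n}R_j^l[a_j,R_j]R_j^{n-1-l}$, and use that $R_j$ contracts $L^2$ and $L^r$. This gives $\|[a_j,Q(R_j)]f\|_2\le C_Q\,o_j\|f\|_r$.

For $s>t\ge0$,
\[
 (\sqrt s-\sqrt t)^{2\rho}\le s^{\rho-2}(s-t)^2\lesssim(s-t)(s^{\rho-1}-t^{\rho-1}).
\]
The matrix $R_j^\sharp$ is symmetric and sub-Markovian, and the resolvent identity gives $(I-R_j^\sharp)\omega_{j+1}=\omega_j-\omega_{j+1}$. Hence, by convexity,
\[
 o_j^{2\rho}\lesssim\langle(I-R_j^\sharp)\omega_{j+1},\omega_{j+1}^{\rho-1}\rangle
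 \le\rho^{-1}\bigl(\|\omega_j\|_\rho^\rho-\|\omega_{j+1}\|_\rho^\rho\bigr).
\]
Thus $\sum_jo_j^{2\rho}\lesssim1$. By H\"older's inequality, the last sum in \eqref{eq:split} is at most a constant times $C_Q^2(\sum_j\|f_j\|_r^r)^{2/r}$. Take the supremum over $\omega$.
\end{proof}

\section{\texorpdfstring{$L^p$}{Lp} holomorphic functional calculus}

\subsection{The boundary calculus and imaginary powers}\label{subsec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:A}, except sharpness]
By Lemma~\ref{lem:reduce} we remain in the finite setting. Comparing $\cS_3m(L)f$ with $\cS_1f$ in \eqref{eq:LP}, we see that
\begin{equation}\label{eq:diag}
 \|m(L)\|_{Y\to Y}\lesssim\bigl\|(f_j)\mapsto(m(L)\psi^2(2^jL)f_j)\bigr\|_{Z\to Z}.
\end{equation}

\medskip
\noindent\emph{Step 1. The boundary calculus.}
We pass from square-function bounds for the semigroup to multipliers by Fourier expansion, as Kriegler--Weis \cite{KrW} do on the half-line. Let $1/2<s\le1$ and $\cH_\sigma^s(m)\le1$. Put
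\[
 m_j(\lambda)=m(2^{-j}\lambda)\lambda^2e^{-\lambda},\qquad b_j^\pm(u)=m_j(ue^{\pm i\sigma})\mathbf 1_{\{u>0\}}.
\]
The smooth dyadic piece of $b_j^\pm$ at $u\simeq2^n$ has $H^s$ norm $O(2^{|n|/2}2^{2n}e^{-c2^n})$. Summing over $n\in\Z$ gives $\|b_j^\pm\|_{H^s}\lesssim1$. For $\lambda>0$ and real $u$,
\[
 \frac{e^{\pm i\sigma}}{ue^{\pm i\sigma}-\lambda}=\mp i\int_0^\infty e^{\pm itu}e^{-te^{\pm i\phi}\lambda}\,dt.
\]
Cauchy's formula on $\partial\Sigma_\sigma$ therefore reads
\[
 m_j(\lambda)=\sum_\pm\int_0^\infty h_j^\pm(t)e^{-te^{\pm i\phi}\lambda}\,dt,\qquad h_j^\pm(t)=\frac1{2\pi}\int_\R b_j^\pm(u)e^{\pm itu}\,du.
\]
Consequently,
\[
 m(L)\psi^2(2^jL)=\sum_\pm\int_0^\infty h_j^\pm(t)\,P_{2^j(1+te^{\pm i\phi})}\,dt.
\]
Let $I_n=[2^n-1,2^{n+1}-1]$, $n\ge0$. Cauchy--Schwarz and Plancherel give $\|h_j^\pm\|_{L^1(I_n)}\lesssim2^{n(1/2-s)}$. By \eqref{eq:diag}, \eqref{eq:avg} and Proposition~\ref{prop:log},
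\[
 \|m(L)\|_{Y\to Y}\lesssim\sum_{n\ge0}(n+1)2^{n(1/2-s)}<\infty.
\]
This proves (i).

\medskip
\noindent\emph{Step 2. Expansion of the imaginary powers.}
Part (i) covers bounded $\tau$, and the complex conjugate of the matrix $L$ is again a generator. So it suffices to treat $L^{-i\tau}$ for large positive $\tau$. For $\lambda>0$,
\[
 \lambda\int_0^\infty t^{i\tau}e^{-te^{i\phi}\lambda}\,dt=\Gamma(1+i\tau)e^{-i\phi}e^{\phi\tau}\lambda^{-i\tau},
\]
and $|\Gamma(1+i\tau)|\simeq\tau^{1/2}e^{-\pi\tau/2}$. Choose $\chi$ in \eqref{eq:W} with $\sum_l\chi(2^{-l}u)=1$ for $u>0$. Then
\[
 e^{-\sigma\tau}\lambda^{-i\tau}=\sum_{l\in\Z}c_l\,2^l\lambda\,W_\chi(2^l\lambda),\qquad|c_l|\simeq1.
\]
By integration by parts, multiplying $W_\chi$ by $e^{i\phi}\lambda$ replaces $\chi(u)$ by $i\chi(u)/u+\chi'(u)/\tau$. Hence $\lambda^2W_\chi=W_{\tilde\chi}$ with $\|\tilde\chi\|_{C^2}\lesssim1$, and
\begin{equation}\label{eq:expand}
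 e^{-\sigma\tau}\bD_\tau=\sum_{l\le0}c_l2^l\,\bL^3e^{-2\bL}W_\chi(2^l\bL)+\sum_{l>0}c_l2^{-l}\,\bL e^{-2\bL}W_{\tilde\chi}(2^l\bL).
\end{equation}
In cases (O) and (F), the operators $\bL^ae^{-2\bL}$ are bounded on $B$, by \eqref{eq:D} and Cauchy's formula. Proposition~\ref{prop:single}, applied to the generators $2^lL$, gives
\begin{equation}\label{eq:DB}
 \|\bD_\tau\|_{B\to B}\lesssim e^{\sigma\tau},\qquad\tau\ge\tau_0.
\end{equation}

\medskip
\noindent\emph{Step 3. A bound for all exponents.}
We use transference for semigroups, as in \cite{HaaseTr}. Fix $l$, and put $\bT_t=\bP_{2^lte^{i\phi}}$ and $A=\log(2+2^l\tau)$. Proposition~\ref{prop:log}, applied to $L/2$, gives $\|\bP_{1/2}\bT_t\|_{Z\to Z}\lesssim A$ for $0\le t\le16\tau$. With $u(t)=\mathbf1_{[0,16\tau]}(t)\bP_{1/2}\bT_tF$,
\[
 \bP_1W_\chi(2^l\bL)F=\frac1\tau\int_0^\tau\bP_{1/2}\bT_s\Bigl(\int h(t)u(t-s)\,dt\Bigr)ds.
\]
We have $\|h\|_1\lesssim\tau^{1/2}$, and $\|\widehat h\|_\infty\lesssim1$ by van der Corput's lemma. With $b,c$ as in \eqref{eq:bc}, convolution with $h$ thus has norm $O(\tau^{1/2})$ on $L^2(\R;Z_{b,c})$ and norm $O(1)$ on $L^2(\R;Z_{2,2})$. By interpolation of mixed norms \cite{BP}, its norm on $L^2(\R;Z)$ is $O(\tau^{k/2})$. Since $\|u\|_{L^2(\R;Z)}\lesssim A\tau^{1/2}\|F\|_Z$, Cauchy--Schwarz in $s$ yields
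\[
 \|\bP_1W_\chi(2^l\bL)\|_{Z\to Z}\lesssim A^2\tau^{k/2}.
\]
The same holds for $\tilde\chi$. By \eqref{eq:KW} and \eqref{eq:expand}, for every $(p,q)\ne(2,2)$,
\begin{equation}\label{eq:DZ}
 \|\bD_\tau\|_{Z\to Z}\lesssim\tau^{k/2}\log^2(2+\tau)\,e^{\sigma\tau}.
\end{equation}
Together with \eqref{eq:diag}, this proves (iii).

\medskip
\noindent\emph{Step 4. A smaller rate modulo $B$.}
We claim that in cases (O) and (F) there is $\sigma'<\sigma$ such that
\begin{equation}\label{eq:DF}
 \|\bD_\tau F\|_Z\le Ce^{\sigma'\tau}\|F\|_Z+C_\tau\|F\|_B,\qquad\tau\ge\tau_0.
\end{equation}
Case (O) with $q=2$ is Lemma~\ref{lem:comm}. Otherwise choose
\[
 (p_0,q_0;p_1,q_1)=(p,2;p,p')\ \text{ in (O)},\qquad(p_0,q_0;p_1,q_1)=(q,q;q',q)\ \text{ in (F)}.
\]
Put $1/p(z)=(1-z)/p_0+z/p_1$, and define $q(z)$ likewise. Then $(p,q)=(p(\theta),q(\theta))$ for some $0<\theta<1$, and $\sigma_{p_1,q_1}=\sigma$. Let $\|F\|_Z=1$, write $|F_\iota|^2=\sum_j|F_{\iota j}|^2$ and $N=\|(|F_\iota|)\|_{\ell^q}$, and set
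\[
 F(z)_{\iota j}=\frac{F_{\iota j}}{|F_\iota|}\Bigl(\frac{|F_\iota|}N\Bigr)^{q/q(z)}N^{p/p(z)},
\]
with value zero where $F_\iota=0$. Then $F(\theta)=F$. The function $F(z)$ has norm one in $Z_{p_0,q_0}$ on $\Rea z=0$, and in $Z_{p_1,q_1}$ on $\Rea z=1$.

Let $N_0(x)=(\sum_j\|f_j(x)\|_{\ell^q}^r)^{1/r}$, so that $N_0\le N$ and $\|N_0\|_p=\|F\|_B$. We estimate
\[
 w^r:=\sum_j\|F(it)_j\|_{L^r(X;\ell^{q_0})}^r.
\]
In case (F), $w^q=\int N^{p-q}N_0^q\le\int N_0^p$. In case (O) put $y_j=\|F(it)_j\|_{\ell^2}/N$. Then $\sum_jy_j^2=1$ and, since $q\le2$,
\[
 y_j^2\le\|f_j\|_{\ell^q}^q/N^q\le(N_0/N)^q.
\]
With $\gamma=q(p-2)/2\in(0,p)$ we get $w^p\le\int N^{p-\gamma}N_0^\gamma\le\|N_0\|_p^\gamma$. In both cases $w\le\|F\|_B^\kappa$ for some $\kappa=\kappa(p,q)>0$.

On $\Rea z=0$ apply Lemma~\ref{lem:comm}. In case (F) it is applied to each coordinate, and the $q$th powers are summed. On $\Rea z=1$ apply \eqref{eq:DZ}. Complex interpolation gives
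\[
 \|\bD_\tau F\|_Z\lesssim\bigl(1+C_\tau\|F\|_B^\kappa\bigr)^{1-\theta}(\tau e^{\sigma\tau})^\theta.
\]
Since $C_\tau x^\kappa\le1+C_\tau'x$ on $[0,1]$, this proves \eqref{eq:DF} for any $\sigma'\in(\theta\sigma,\sigma)$.

\medskip
\noindent\emph{Step 5. Iteration.}
Inequality \eqref{eq:DF} is of Doeblin--Fortet type \cite{DF}, and we iterate it in the usual way. Put $V_\tau=e^{-\sigma\tau}L^{-i\tau}$. The entries of $\cS_{a+2}V_\tau f$ and of $e^{-\sigma\tau}\bD_\tau\cS_af$ have the same moduli. By \eqref{eq:DB} and \eqref{eq:LP},
\[
 \|\cS_3V_\tau f\|_B\lesssim\|\cS_1f\|_B\lesssim\|f\|_Y,\qquad\tau\ge\tau_0.
\]
By \eqref{eq:DF} and \eqref{eq:LP}, we can fix $\tau_1=\tau_1(p,q)$ so large that
\[
 \|V_{\tau_1}f\|_Y\le C\|\cS_5V_{\tau_1}f\|_Z\le\tfrac12\|f\|_Y+C'\|\cS_3f\|_B.
\]
Apply this to $V_\tau f$. We get $\|V_{\tau+\tau_1}\|\le\frac12\|V_\tau\|+C''$ for $\tau\ge\tau_0$. By (i), $\|V_\tau\|\lesssim1$ on $[0,\tau_0+\tau_1]$. Hence $\sup_{\tau\ge0}\|V_\tau\|\lesssim1$, which is (ii) in cases (O) and (F).

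For $p>2$, the bound on $L^p(\ell^2)$ contains the scalar bound, and so gives the bound on $L^p(\ell^p)$. Interpolation covers $2\le q\le p$. We have now treated $p'<q\le p$ and $q'<p<q$. Every other pair with $q\ne p'$ is dual to one of these.
\end{proof}

\subsection{Sharpness of the order and of the growth}\label{subsec:sharp}

Set $m(0)=0$, and let $\fN(m)$ be the supremum of $\|m(L)\|_{Y\to Y}$ over all generators. The next theorem completes the proof of Theorem~\ref{thm:A}.

\begin{theorem}\label{thm:sharp}
Let $1<p,q<\infty$ with $(p,q)\ne(2,2)$.
\begin{enumerate}
\item[(a)] There is no constant $C$ with $\fN(m)\le C\,\cH_\sigma^{1/2}(m)$ for all $m\in H^\infty(\Sigma_\sigma)$.
\item[(b)] $\fN(\lambda^{i\tau})\ge e^{\sigma|\tau|}$ for all $\tau\in\R$.
\item[(c)] If $q=p'$, then $\fN(\lambda^{i\tau})\gtrsim(1+|\tau|)^{|\frac12-\frac1p|}e^{\sigma|\tau|}$.
\end{enumerate}
\end{theorem}

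For $1<r<\infty$ and $y\in\R$ put $\xi_r=\frac12\cos\sigma_r$ and $w_r(y)=1/r\pm i(\xi_r+y)$, with the sign $+$ exactly when $r\ge2$. Then
\[
 d_r(y):=w_r(y)(1-w_r(y))=e^{i\sigma_r}(\xi_r+y)+y^2.
\]
This parabola lies in $\overline{\Sigma_{\sigma_r}}\setminus\{0\}$ and touches the upper boundary ray at $y=0$.

\begin{lemma}\label{lem:model}
Let $m\in H^\infty(\Sigma_\theta)$ for some $\theta>\sigma$, and let $\delta>0$. The following Fourier multipliers, indexed by $l\in\Z$, have norm at most $\fN(m)$:
\begin{enumerate}
\item[(a)] $m(d_r(l\delta))$ on $L^r(\T)$, for $r\in\{p,q\}$;
\item[(b)] $\operatorname{diag}_{1\le\nu\le N}\,m(d_p(l\delta)+a_\nu e^{i\sigma_q})$ on $L^p(\T;\ell^q_N)$, for any $a_1,\dots,a_N>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $Q_n=\{-1,1\}^n$ the uniform probability. Put $\varepsilon=n^{-1/4}$ and
\[
 S(x)=\varepsilon\sum_jx_j,\qquad\Delta_nf(x)=\frac1{2n\varepsilon^2}\sum_j\bigl(f(x)-f(x^{(j)})\bigr),
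\]
where $x^{(j)}$ is $x$ with its $j$th sign changed. This is a generator. For $w=w_r(y)$ let $v^r_y=e^{wS}/\|e^{wS}\|_r$. The probability measure $\pi_n$ with density $|v^r_y|^r$ is proportional to $e^S$ and does not depend on $y$. Under $\pi_n$ the $x_j$ are independent with mean $\tanh\varepsilon$. The ratio
\[
 \frac{\Delta_nv^r_y}{v^r_y}=\frac1{2n\varepsilon^2}\sum_j(1-e^{-2w\varepsilon x_j})
\]
has mean $w(1-w)+O(\varepsilon^2)$. By the Marcinkiewicz--Zygmund inequality, it differs from its mean by $O(n^{-1/4})$ in $L^r(\pi_n)$. Hence
\begin{equation}\label{eq:eigen}
 \|(\Delta_n-d_r(y))v^r_y\|_r\to0\qquad(n\to\infty).
\end{equation}
For real $\xi\ne0$ we have $|\int e^{i\xi S}d\pi_n|=(1-\xi^2\varepsilon^2/2+O(\varepsilon^4))^n\to0$. So $\delta S$ becomes equidistributed modulo $2\pi$ under $\pi_n$. For finitely many scalar or vector coefficients $c_l$, it follows that
\begin{equation}\label{eq:equi}
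 \Bigl\|\sum_lc_lv^r_{l\delta}\Bigr\|_{L^r(Q_n)}\to\Bigl\|\sum_lc_le^{ilt}\Bigr\|_{L^r(\T)}.
\end{equation}

For $\lambda_0\in\overline{\Sigma_\sigma}\setminus\{0\}$, the quotient $(m(\lambda)-m(\lambda_0))/(\lambda-\lambda_0)$ belongs to $H^\infty(\Sigma_\theta)$. By Theorem~\ref{thm:A}(i), uniformly in $L$,
\begin{equation}\label{eq:quot}
 \|m(L)v-m(\lambda_0)v\|_Y\le C_{m,\lambda_0}\|(L-\lambda_0)v\|_Y.
\end{equation}
Now \eqref{eq:eigen}--\eqref{eq:quot}, used in one coordinate, prove (a) for $r=p$. For $r=q$ we use the translation embedding of \cite[Theorem~3.1]{He},
\[
 \mathcal Jf(x)=\bigl(2^{-n/q}f(xx')\bigr)_{x'\in Q_n}.
\]
It commutes with $\Delta_n$, and $\|\mathcal Jf(x)\|_{\ell^q}=\|f\|_q$ for every $x$. So the same argument applies to the functions $\mathcal Jv^q_{l\delta}$.

For (b), let $L$ act on $Q_n^{N+1}$ as the sum of $\Delta_n$ in $x_0$ and of $(a_\nu/\xi_q)\Delta_n$ in $x_\nu$, $1\le\nu\le N$. Take $N$ disjoint blocks of coordinates in $\ell^q$, and place $v^p_{l\delta}(x_0)\,\mathcal Jv^q_0(x_\nu)$ in the $\nu$th block. By \eqref{eq:eigen}, this is an approximate eigenfunction in $Y$ with eigenvalue $d_p(l\delta)+a_\nu e^{i\sigma_q}$. A combination of these functions with coefficients $c_{l,\nu}$ has norm $\|(\sum_lc_{l,\nu}v^p_{l\delta})_\nu\|_{L^p(\ell^q_N)}$. Conclude by \eqref{eq:equi} and \eqref{eq:quot}.
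\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Choose $r\in\{p,q\}$ with $\sigma_r=\sigma$; then $r\ne2$. By complex conjugation it is enough to consider $\lambda^{-i\tau}$ with $\tau\ge0$. Since $\arg d_r(0)=\sigma$, Lemma~\ref{lem:model}(a) gives (b).

\medskip
\noindent\emph{Step 1. Conjugate exponents.}
By duality assume $p>2$ and $q=p'$. By (b) we may take $\tau$ large. Put $\delta=1/\tau$ and $N=\lfloor\varepsilon\sqrt\tau\rfloor$, with a small absolute constant $\varepsilon$. Since $\xi_p\le1/2$, we can choose $a_\nu>0$ with $(\xi_p+a_\nu)^{-1}=\nu/N$ for $1\le\nu\le N$. For $|l|<N$,
\[
 \bigl(d_p(l\delta)+a_\nu e^{i\sigma}\bigr)^{-i\tau}=e^{\sigma\tau}(\nu/N)^{i\tau}e^{-il\nu/N}\bigl(1+O(\varepsilon^2)\bigr).
\]
Let $K(t)=N^{-2}\sum_{|l|<N}(N-|l|)e^{ilt}$. Then $K(0)=1$ and $0\le K(t)\lesssim(1+N|t|)^{-2}$ for $|t|\le\pi$. Hence $(K(t+\nu/N))_\nu$ has norm $O(1)$ in $L^p(\T;\ell^q_N)$. The multiplier in Lemma~\ref{lem:model}(b) moves all $N$ bumps to the origin: every coordinate of the image has modulus at least $e^{\sigma\tau}/2$ for $|t|\le1/(4N)$. Therefore
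\[
 \fN(\lambda^{-i\tau})\gtrsim N^{\frac1q-\frac1p}e^{\sigma\tau}\simeq\tau^{\frac12-\frac1p}e^{\sigma\tau}.
\]
This proves (c).

\medskip
\noindent\emph{Step 2. Failure of the order $1/2$.}
For $0<\kappa<1$ put $\beta_\kappa(z)=1-(z/(1+z))^\kappa$. This function is holomorphic off $[-1,0]$ and vanishes at infinity. On $\Rea z>0$ it is univalent and bounded by $2$, and its image has area at most $\kappa\pi/2$. As $\kappa\to0$, it tends to zero uniformly on $\{\Rea z\ge0,\ |z|\ge1/2\}$. Given signs $\epsilon_1,\dots,\epsilon_N$, let
\[
 M(z)=\sum_{l=1}^N\epsilon_l\,\beta_\kappa\bigl(z+e^{-1/\kappa^2}-il\bigr).
\]
Then $M(il)\to\epsilon_l$ as $\kappa\to0$. For small $\kappa$, $|M|\le3$ on the right half-plane, and the Dirichlet integral of $M$ there is at most one. By Douglas' formula, $\|M(i\,\cdot)\|_{\dot H^{1/2}(\R)}\lesssim1$.

Put $m_\delta(\lambda)=M(e^{i\phi}(\lambda-d_r(0))/\delta)$. The argument of $M$ has nonnegative real part for $\lambda\in\overline{\Sigma_\sigma}$. So the singularities of $m_\delta$ form a compact set disjoint from $\overline{\Sigma_\sigma}$, and $m_\delta$ is bounded on a larger sector. On the upper ray, $m_\delta(ue^{i\sigma})=M(i(u-\xi_r)/\delta)$. The $\dot H^{1/2}$ seminorm is invariant under affine changes of variable, and $\|\eta b\|_{H^{1/2}}\lesssim\|b\|_\infty+\|b\|_{\dot H^{1/2}}$. On a fixed sector around the lower ray, $m_\delta\to0$ uniformly as $\delta\to0$. Hence
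\[
 \limsup_{\delta\to0}\cH_\sigma^{1/2}(m_\delta)\lesssim1,
\]
uniformly in $N$ and in the signs. On the other hand,
\[
 m_\delta(d_r(l\delta))=M(il+e^{i\phi}l^2\delta)\to M(il).
\]
Suppose the estimate in (a) held. Let $\delta\to0$ and then $\kappa\to0$ in Lemma~\ref{lem:model}(a). All changes of sign of Fourier coefficients in $\{1,\dots,N\}$ would be uniformly bounded on $L^r(\T)$. But $\|\sum_{l=1}^Ne^{ilt}\|_r\simeq N^{1-1/r}$, whereas random signs give $N^{1/2}$. This contradicts $r\ne2$.
\end{proof}

\section{Applications}\label{sec:app}

For $0<\gamma<\phi_{p,q}$ let $\mathcal M_\gamma f=\sup_{z\in\Sigma_\gamma}|P_zf|$, taken coordinatewise. This operator is bounded on $L^p(X;\ell^q)$ by \cite[Corollary~4.2]{He}; the scalar case is \cite[Theorem~12]{CD}. Theorem~\ref{thm:A} improves the dependence of the bound on $\gamma$.

\begin{corollary}
Let $L$ be a generator, $1<p,q<\infty$ and $q\ne p'$. For $0<\gamma<\phi_{p,q}$,
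\[
 \|\mathcal M_\gamma f\|_{L^p(X;\ell^q)}\le C_{p,q}(\phi_{p,q}-\gamma)^{-1/2}\|f\|_{L^p(X;\ell^q)}.
\]
\end{corollary}

\begin{proof}
We follow Cowling's Mellin argument \cite{Cowling}. For $|\theta|\le\gamma$ and $\lambda>0$,
\[
 e^{-e^{i\theta}\lambda}-e^{-\lambda}=\frac1{2\pi}\int_\R\Gamma(i\tau)(e^{\theta\tau}-1)\lambda^{-i\tau}\,d\tau.
\]
By Stirling's formula,
\[
 \mathcal M_\gamma f\le\sup_{t>0}|P_tf|+C\int_\R(1+|\tau|)^{-1/2}e^{-(\pi/2-\gamma)|\tau|}\,|L^{-i\tau}(I-\Pi_0)f|\,d\tau.
\]
The first term is controlled by \cite[Theorem~2]{Xu}. For the second, use Minkowski's inequality and Theorem~\ref{thm:A}(ii).
\end{proof}

The same computation gives the exponent $-1$ from \eqref{eq:CD} in the scalar case, and $-5/2$ from the bound in \cite{He}.

\end{document}
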